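# Stability of the Hertz regime for nonlinearly elastic bodies in contact

Claude

*Autonomous unpublished manuscript*

## Abstract

We derive the Hertz law of contact from three-dimensional nonlinear elasticity. We consider convex, possibly anisotropic grains in a rigid container. They are free to move and rotate, and interact only through non-interpenetration of matter. We prove that, at small energy, the elastic energy is asymptotically equivalent to a sum of pair interactions proportional to the power $5/2$ of the overlaps, uniformly in the number of grains. For dead loads of size $\varepsilon$ we obtain a stability alternative, modelled on the one of Tolotti for free plates. Either an optimal rigid placement carries a self-stress, or the elastic energy is $O(\varepsilon^{5/3})$ and quasi-minimizers converge to the Hertz solution near each loaded contact. We also exhibit loads that are incompatible with this scaling.

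**Keywords**: Hertz contact · Nonlinear elasticity · Non-interpenetration · Optimal rotations · Granular matter

**AMS Classification**: 74M15 · 74B20 · 74G65 · 49J45

## 1 Introduction

In 1882 Hertz [7] computed the force between two elastic bodies that touch at a point and are pressed together by a distance $\delta$. The force is proportional to $\delta^{3/2}$, and the energy to $\delta^{5/2}$. This law, extended to anisotropic materials by Willis [18], is the starting point of contact mechanics [8]. Summed over pairs of grains, it gives a standard model of granular matter and jamming [13]. Its classical derivation postulates that the material is linear, that each body can be replaced by a half-space, that non-interpenetration is an inequality between normal displacements, and that different contacts do not interact. The problem we address is to deduce the law from nonlinear elasticity without these postulates.

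The variational derivation of linear elasticity goes back to Dal Maso, Negri and Percivale [4]. It rests on the rigidity estimate of Friesecke, James and Müller [5], and pure traction problems were later treated in [10, 12]. The result closest to ours is due to Maddalena, Percivale and Tomarelli [11], who derived the Signorini problem for one body on a flat rigid obstacle. There the undeformed body touches the obstacle along a set of positive capacity, and loads of size $\varepsilon$ produce an energy of order $\varepsilon^2$. The linearization of non-interpenetration was studied in [1] for cracks, and small contact zones were analysed within linear elasticity in [2]. None of these works covers the Hertz law. We know of no derivation from nonlinear elasticity, even for one ball on a rigid plane.

There are two difficulties. First, a point has zero capacity, so linearizing around the touching configuration gives a problem without solutions. The strain concentrates in a region of size $\varepsilon^{1/3}$, while non-interpenetration acts at the smaller scale $\varepsilon^{2/3}$. Second, the bodies are free. The position of the contacts is unknown, and the work done on rigid motions, of order $\varepsilon$, is much larger than the expected elastic energy $\varepsilon^{5/3}$. Hence the scaling of the elastic energy cannot be read off from the total energy.

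Tolotti [17] met the second difficulty for plates under Neumann conditions. He combined the optimal rotations of Maor and Mora [12] with the exclusion principle of Lecumberry and Müller [9]. The load first selects a set of rigid states. A quasi-minimizing sequence is then rescaled by its own elastic energy, and a stability condition on the selected states rules out every scaling but one. Testing with soft modes gives, in addition, a necessary compatibility condition on the load. We carry this scheme over to contact, with *optimal placements* of the grains in place of optimal rotations.

Our first result, Theorem 2.1, does not involve loads. It shows that the nonlinear energy and the Hertz pair energy agree up to a factor tending to one, with constants independent of the number of grains. Its main step is a double blow-up, which turns non-interpenetration into the Hertz inequality. Under dead loads we then prove the following alternative (Theorem 2.4):

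- either some optimal placement carries a self-stress (failure of condition (S)),
- or the Hertz regime is valid: the elastic energy is $O(\varepsilon^{5/3})$, the Hertz forces balance the loads, and near each loaded contact the displacement converges to the Hertz solution.

If the loads cannot be balanced at some optimal placement, the scaling $\varepsilon^{5/3}$ fails (Theorem 2.3). Example 4.4 gives $\varepsilon^{5/4}$ instead. Finally, Theorem 2.5 identifies the placement and the forces that elasticity selects when rigid statics leaves them undetermined. All results concern frictionless statics, and we do not give rates of convergence.

Section 2 contains the setting and the statements. Section 3 proves Theorem 2.1, and Section 4 treats loads. Appendix A concerns the half-space problem and Appendix B the geometry of placements.

## 2 Notations and main results

### 2.1 Notations and functional setting

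We write $D_r(z)$ for an open ball and $s_+=\max\{s,0\}$. The *grains* $\Omega_1,\dots,\Omega_n\subset\mathbb R^3$ are bounded, open and convex, with $C^2$ boundary and positive principal curvatures. The *walls* are the half-spaces
$$B_j=\{z: z\cdot m_j>s_j\},\qquad j=n+1,\dots,N,$$
where the $m_j$ are distinct unit vectors. The container $K=\mathbb R^3\setminus\bigcup_{j>n}B_j$ is assumed bounded.

Each grain has a Borel energy density $W_i:\mathbb R^{3\times3}\to[0,+\infty]$ such that

- (W1) $W_i(\mathrm{Id})=0$,
- (W2) $W_i$ is $C^2$ near $\mathrm{SO}(3)$,
- (W3) $W_i(RM)=W_i(M)$ for all $R\in \mathrm{SO}(3)$ and all $M$,
- (W4) $W_i(M)\ge C^{-1}\operatorname{dist}^2(M,\mathrm{SO}(3))$.

The form $Q_i=D^2W_i(\mathrm{Id})$ depends only on the symmetric part of its argument, and is positive definite on symmetric matrices.

A deformation $y=(y_1,\dots,y_n)$, with $y_i\in W^{1,2}(\Omega_i;\mathbb R^3)$, is *admissible* if there are sets $G_i\subset\Omega_i$ of full measure whose images $y_i(G_i)$ are pairwise disjoint and contained in $K$. We write $y\in\mathcal A$ and set
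$$E(y)=\sum_{i=1}^n E_i(y_i),\qquad E_i(y_i)=\int_{\Omega_i}W_i(\nabla y_i)\,dx .$$

A *placement* is an $n$-tuple $q$ of rigid motions $q_i(x)=R_ix+b_i$, and we put $B_i=q_i(\Omega_i)$. A *pair* is $c=(i,j)$ with $i\le n$ and $i<j\le N$. Its *overlap* is
$$\delta_c(q)=\min_{|\nu|=1}\Big(\sup_{z\in B_i}z\cdot\nu-\inf_{z\in B_j}z\cdot\nu\Big).$$
It is positive exactly when $B_i\cap B_j\neq\emptyset$, and otherwise equals $-\operatorname{dist}(B_i,B_j)$. With $\delta_0>0$ from Lemma B.1, consider the compact sets
$$\mathcal P=\{q:\delta_c(q)\le0\ \ \forall c\},\qquad \mathcal P_0=\{q:\delta_c(q)\le\delta_0\ \ \forall c\}.$$

By that lemma, if $\delta_c\le\delta_0$ the minimizing direction $\nu_c$ is unique. Moreover, there are *contact points* $z_c^-\in\partial B_i$ and $z_c^+=z_c^--\delta_c\nu_c\in\partial B_j$, with outer normals $\nu_c$ and $-\nu_c$. Let $A_c^-$ and $A_c^+$ be the nonnegative second fundamental forms at these points, seen as forms on $\nu_c^\perp$. Then $A_c=A_c^-+A_c^+$ is positive definite.

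Let $\mathbb H^\pm=\{X:\pm X\cdot\nu_c>0\}$ and $\mathcal D^\pm=\{U\in L^6(\mathbb H^\pm;\mathbb R^3):\nabla U\in L^2\}$. For $d>0$, let $\mathcal K_c(d)$ be the set of $U=(U^-,U^+)\in\mathcal D^-\times\mathcal D^+$, with $U^+=0$ if $j$ is a wall, such that
$$(U^+-U^-)\cdot\nu_c\ \ge\ d-\tfrac12A_cX\cdot X\qquad\text{a.e. on }\nu_c^\perp. \tag{2.1}$$
The *Hertz solution* with indentation $d$ is the unique minimizer over $\mathcal K_c(d)$ of
$$\mathcal E_c(U)=\frac12\int_{\mathbb H^-}Q_i(R_i^T\nabla U^-R_i)\,dX+\frac12\int_{\mathbb H^+}Q_j(R_j^T\nabla U^+R_j)\,dX .$$
Here and below, terms that refer to a wall are omitted. By Proposition A.1 the minimum is $\frac25\kappa_c(q)d^{5/2}$, where the *stiffness* $\kappa_c(q)$ is positive and continuous. Its classical value for isotropic balls is recalled in Remark A.2. The *Hertz energy* of $q\in\mathcal P_0$ is
$$E^{\mathrm H}(q)=\frac25\sum_c\kappa_c(q)\,\delta_c(q)_+^{5/2}.$$

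For the statements involving loads we fix $f_i\in L^2(\Omega_i;\mathbb R^3)$ and assume $\mathcal P\ne\emptyset$. We set
$$F(y)=\sum_i\int_{\Omega_i}f_i\cdot y_i\,dx,\qquad J_\varepsilon=E-\varepsilon F\ \text{ on }\mathcal A,\qquad J^{\mathrm H}_\varepsilon=E^{\mathrm H}-\varepsilon F\ \text{ on }\mathcal P_0 .$$
The set of *optimal placements* and the *energy gain* due to elasticity are
$$\mathcal O=\operatorname*{argmax}_{\mathcal P}F,\qquad \Delta_\varepsilon=-\varepsilon F_*-\inf_{\mathcal A}J_\varepsilon\ge0,\qquad\text{where } F_*=\max_{\mathcal P}F .$$

A *rigid velocity* is an $n$-tuple $V$ of fields $V_i(z)=\omega_i\wedge z+v_i$, with $V_j=0$ for walls. We denote by $e^{tV}q$ the placement obtained by following their flows for time $t$. The corresponding derivatives are
$$DF(q)V=\sum_i\int_{\Omega_i}f_i\cdot V_i(q_i)\,dx,\qquad D\delta_c(q)V=\nu_c\cdot\big(V_i(z_c^-)-V_j(z_c^+)\big).$$

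A *system of contact forces* at $q\in\mathcal P$ is a family $p_c\ge0$ with $p_c=0$ whenever $\delta_c(q)<0$. It is a *self-stress* if $p\neq0$ and $\sum_cp_cD\delta_c(q)=0$. It belongs to $\Lambda(q)$ if
$$\sum_cp_cD\delta_c(q)=DF(q),$$
that is, if forces and moments are balanced on every grain. Finally, the complementary energy and its optimal value are
$$\Phi(q,p)=\frac35\sum_c\kappa_c(q)^{-2/3}p_c^{5/3},\qquad \Phi_*=\sup_{q\in\mathcal O}\ \inf_{p\in\Lambda(q)}\Phi(q,p)\in[0,+\infty].$$

### 2.2 Main results

We begin with the Hertz law itself.

**Theorem 2.1.** *There is $C>0$, and for every $\eta>0$ there are $E_0,\delta_1>0$, with the following properties.*

*(i) If $y\in\mathcal A$ and $E_i(y_i)\le E_0$ for all $i$, there is $q\in\mathcal P_0$, chosen independently of $\eta$, such that*
$$\|y-q\|_{W^{1,2}}^2\le CE(y),\qquad E^{\mathrm H}(q)\le(1+\eta)E(y).$$

*(ii) If $\delta_c(q)\le\delta_1$ for all pairs, there is $y\in\mathcal A$, made of smooth orientation-preserving embeddings with disjoint images, such that*
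$$\|y-q\|_{W^{1,2}}^2\le CE^{\mathrm H}(q),\qquad E(y)\le(1+\eta)E^{\mathrm H}(q).$$

*The constants depend only on $\eta$, on the list of distinct grain types $(\Omega_i,W_i)$ and on the normals $m_j$. They do not depend on $n$ or on the positions of the walls.*

Because of the regularity in (ii), nothing changes if $\mathcal A$ is restricted further, for instance by the Ciarlet–Nečas condition [3].

From now on the grains, the container and the loads are fixed. The loaded problem always reduces to a finite-dimensional one.

**Corollary 2.2.** *For every $\eta\in(0,1)$ there is $C_\eta$ such that, for small $\varepsilon$,*
$$\min_{\mathcal P_0}\big((1-\eta)E^{\mathrm H}-\varepsilon F\big)-C_\eta\varepsilon^2\le\inf_{\mathcal A} J_\varepsilon\le\min_{\mathcal P_0}\big((1+\eta)E^{\mathrm H}-\varepsilon F\big)+C_\eta\varepsilon^2 .$$

The size of the energy is decided by a stability condition and a compatibility condition:

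- **(S)** no optimal placement carries a self-stress;
- **(C)** $\Lambda(q)\ne\emptyset$ for every $q\in\mathcal O$.

Condition (S) holds, for example, for a pile of grains in a corner or in a funnel (Remark B.3).

**Theorem 2.3.** *If (C) fails, then (S) fails and $\varepsilon^{-5/3}\Delta_\varepsilon\to+\infty$.*

We call $(y^\varepsilon)\subset\mathcal A$ *quasi-minimizing* if $J_\varepsilon(y^\varepsilon)\le\inf J_\varepsilon+o(\varepsilon^{5/3})$. For a deformation $y$ and a placement $q$, the displacement of the $i$-th grain is $u_i=y_i\circ q_i^{-1}-\mathrm{id}$, defined on $B_i$. For walls we put $u_j=0$.

**Theorem 2.4.** *Assume (S). Then $\inf J_\varepsilon=\min J_\varepsilon^{\mathrm H}+o(\varepsilon^{5/3})$. Every quasi-minimizing sequence satisfies $E(y^\varepsilon)\le C\varepsilon^{5/3}$. If $q^\varepsilon$ is given by Theorem 2.1(i), then, along a subsequence:*

*(a) $y^\varepsilon\to\bar q$ in $W^{1,2}$, with $\bar q\in\mathcal O$;*

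*(b) $\varepsilon^{-2/3}\delta_c(q^\varepsilon)_+\to d_c$, and the forces $\bar p_c=\kappa_c(\bar q)\,d_c^{3/2}$ belong to $\Lambda(\bar q)$;*

*(c) $\varepsilon^{-5/3}E(y^\varepsilon)\to\frac25\sum_c\bar p_cd_c$;*

*(d) if $c=(i,j)$ and $d_c>0$, the maps*
$$X\mapsto\varepsilon^{-2/3}u^\varepsilon_i\big(z_c^-(q^\varepsilon)+\varepsilon^{1/3}X\big),\qquad X\mapsto\varepsilon^{-2/3}u^\varepsilon_j\big(z_c^-(q^\varepsilon)+\varepsilon^{1/3}X\big)$$
*converge weakly in $W^{1,2}_{\rm loc}(\mathbb H^-)$ and $W^{1,2}_{\rm loc}(\mathbb H^+)$, respectively, to the Hertz solution at $\bar q$ with indentation $d_c$.*

Neither $\mathcal O$ nor $\Lambda(q)$ has to be a singleton. The last theorem says which elements are selected.

**Theorem 2.5.** *Assume (S) and one of the following conditions:*

- *(D) $\Lambda(q)$ is a singleton for every $q\in\mathcal O$;*
- *(L) $F(q)\le F_*-C^{-1}\operatorname{dist}_{L^2}(q,\mathcal O)$ for every $q\in\mathcal P$.*

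*Then*
$$\inf J_\varepsilon=-\varepsilon F_*-\varepsilon^{5/3}\Phi_*+o(\varepsilon^{5/3}),$$
*and the limits in Theorem 2.4 satisfy $\Phi(\bar q,\bar p)=\Phi_*$.*

## 3 The Hertz law

In this section we prove Theorem 2.1. By (W3),
$$E_i(y_i)=\int_{B_i}W_i(\mathrm{Id}+R_i^T\nabla u_iR_i)\,dx .$$
For a pair $c=(i,j)$ we write $B^-=B_i$, $B^+=B_j$, $u^-=u_i$, $u^+=u_j$, and
$$e_c=\|u^-\|^2_{W^{1,2}(B^-)}+\|u^+\|^2_{W^{1,2}(B^+)} .$$
With $r_0$ from Lemma B.1, we let $E_c$ be the elastic energy stored in $B^-\cap D_{r_0}(z_c^-)$ and $B^+\cap D_{r_0}(z_c^+)$.

When only one pair is considered, a rigid motion of space brings it to *normal position*, meaning $z_c^-=0$ and $\nu_c=e_3$. Take a sequence in normal position with overlaps $\delta^k\to0$. Along a subsequence the two bodies and their placements converge, and in a fixed neighbourhood of the origin
$$B_k^-=\{x_3<-\phi_k^-(x')\},\qquad B_k^+=\{x_3>-\delta^k+\phi_k^+(x')\}. \tag{3.1}$$
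Since the boundaries are $C^2$, for every $a_k\to0$ we have
$$a_k^{-2}\phi_k^\pm(a_kX')\to\tfrac12A_c^\pm X'\cdot X'\qquad\text{locally uniformly in }X'\in\mathbb R^2. \tag{3.2}$$
In such arguments $A_c$, $\kappa_c$, $\mathcal K_c$ and $\mathcal E_c$ refer to the limit. We identify $X'$ with $(X',0)$.

We need three lemmas, whose proofs are given after that of the theorem.

**Lemma 3.1.** *Let $D$ be a ball, let $v_k^\pm\to\mathrm{id}$ in $W^{1,2}(D;\mathbb R^3)$, and let $G_k^\pm\subset D$ have full measure. Then $v_k^-(G_k^-)\cap v_k^+(G_k^+)\ne\emptyset$ for large $k$.*

**Lemma 3.2.** *Consider a sequence of non-interpenetrating deformations of one pair, with converging placements in normal position. Suppose that*
$$a_k\to0,\qquad e_c^k\le Ca_k^5,\qquad \delta^k/a_k^2\to d>0 .$$
*Then a subsequence of $U_k^\pm(X)=a_k^{-2}u_k^\pm(a_kX)$ converges weakly in $W^{1,2}_{\rm loc}(\mathbb H^\pm)$ to some $U\in\mathcal K_c(d)$. Along it,*
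$$\liminf a_k^{-5}E_c^k\ge\mathcal E_c(U),\qquad \liminf a_k^{-5}e_c^k\ge\|\nabla U\|_{L^2}^2 .$$

**Lemma 3.3.** *For every $\sigma\in(0,1)$ there is $\delta_1>0$ with the following property. If $0<\delta_c(q)\le\delta_1$, there are $u^\pm\in C_c^\infty(D_\sigma(z_c^\pm);\mathbb R^3)$, with $u^+=0$ for a wall, such that:*

- *$|u^\pm|\le\sigma$ and $|\nabla u^\pm|\le\sigma$;*
- *$(\mathrm{id}+u^-)(B^-)\cap(\mathrm{id}+u^+)(B^+)=\emptyset$;*
- *their total elastic energy is at most $(1+\sigma)\frac25\kappa_c\delta_c^{5/2}$;*
- *$e_c\le C\delta_c^{5/2}$, with $C$ independent of $\sigma$.*

*Proof of Theorem 2.1.* **Step 1.** We claim that for every $\sigma>0$ there is $e_0>0$ such that, for any non-interpenetrating pair, $e_c\le e_0$ implies
$$\delta_c\le\delta_0\qquad\text{and}\qquad\tfrac25\kappa_c(\delta_c)_+^{5/2}\le E_c+\sigma e_c. \tag{3.3}$$
Otherwise there is a sequence violating (3.3) with $e_c^k\to0$. Necessarily $\delta^k>0$, and we may assume that the types of the two bodies are fixed.

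If $\delta^k$ stayed bounded away from zero along a subsequence, $B_k^-\cap B_k^+$ would contain a ball of fixed radius. After a translation, Lemma 3.1 applied to $\mathrm{id}+u_k^\pm$ would contradict non-interpenetration. Hence $\delta^k\to0$, and it is the second inequality in (3.3) that fails.

Pass to normal position and put $a_k=\sqrt{\delta^k}$. The failure of (3.3) gives $e_c^k\le Ca_k^5$. By Lemma 3.2 there is $U\in\mathcal K_c(1)$ with
$$\tfrac25\kappa_c\ge\mathcal E_c(U)+\sigma\|\nabla U\|_{L^2}^2\ge\tfrac25\kappa_c+\sigma\|\nabla U\|_{L^2}^2 .$$
Thus $U=0$, which violates (2.1). The claim follows.

**Step 2.** We prove (i). The rigidity estimate [5, Theorem 3.1] gives $R_i\in\mathrm{SO}(3)$ with
$$\|\nabla y_i-R_i\|_{L^2}\le C\|\operatorname{dist}(\nabla y_i,\mathrm{SO}(3))\|_{L^2}.$$
By (W4) and the Poincaré inequality, there is a placement $q$ with $\|y_i-q_i\|^2_{W^{1,2}}\le CE_i(y_i)$ for each $i$. If $E_0$ is small, (3.3) holds for every pair, so $q\in\mathcal P_0$.

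Now sum (3.3) over the pairs with positive overlap. By Lemma B.1(iii), the regions defining the energies $E_c$ are disjoint within each grain, and each grain occurs in a bounded number of these pairs. Hence $E^{\mathrm H}(q)\le(1+C\sigma)E(y)$, and it suffices to take $\sigma=\eta/C$.

**Step 3.** We prove (ii). With $c_0$ from Lemma B.1, choose
$$\sigma<\min\{\eta,\ 1,\ r_0,\ \delta_0/2,\ c_0r_0^2/3\},$$
and take $\delta_1\le\sigma$ as in Lemma 3.3. On each grain let $u_i$ be the sum of the corrections given by that lemma for the pairs with positive overlap. Their supports are disjoint by Lemma B.1(iii).

Put $y_i=(\mathrm{id}+u_i)\circ q_i$. Since $|\nabla u_i|\le\sigma<1$ and $B_i$ is convex, $y_i$ is an orientation-preserving embedding. The two estimates in (ii) follow by summation.

It remains to exclude collisions. Suppose that $x+u_i(x)=\tilde x+u_j(\tilde x)$, with $x\in B_i$, $\tilde x\in B_j$ and $c=(i,j)$. Then $|x-\tilde x|\le2\sigma$, so $\delta_c\ge-\delta_0$. Since $\nu_c\cdot\tilde x\ge\nu_c\cdot z_c^+$, Lemma B.1(ii) gives
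$$c_0|x-z_c^-|^2\le\nu_c\cdot(z_c^--x)\le\delta_c+2\sigma\le3\sigma .$$
Hence $|x-z_c^-|<r_0$, and $x$ is not moved by the correction of any other pair. The same holds for $\tilde x$. If $\delta_c>0$ this contradicts Lemma 3.3. If $\delta_c\le0$ it gives $x=\tilde x\in B_i\cap B_j=\emptyset$.

All constants come from the geometry of at most three bodies at a time, which proves the stated uniformity. ∎

We turn to the lemmas. The first uses Lipschitz truncation, a tool applied to non-interpenetration also in [14].

*Proof of Lemma 3.1.* By [5, Proposition A.1], every $w\in W^{1,2}(D;\mathbb R^3)$ agrees with a $\frac12$-Lipschitz map outside a set of measure at most $C\|\nabla w\|_{L^2}^2$. Let $w_k$ be this truncation of $v_k^--\mathrm{id}$. The maps $w_k$ are equi-Lipschitz and tend to zero in measure, hence uniformly.

Let $D'$ be the concentric ball of half the radius. By the contraction principle, $(\mathrm{id}+w_k)(D)\supset D'$ for large $k$. The set of points that lie outside $G_k^-$, or at which $\mathrm{id}+w_k\ne v_k^-$, has measure tending to zero. So does its image under the $\frac32$-Lipschitz map $\mathrm{id}+w_k$.

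Thus $v_k^-(G_k^-)$ contains all of $D'$ except a set of vanishing measure. The same holds for $v_k^+(G_k^+)$, so the two sets meet. ∎

*Proof of Lemma 3.2.* **Step 1: compactness.** Extend $u_k^\pm$ to $W^{1,2}(\mathbb R^3;\mathbb R^3)$ with squared norm at most $Ca_k^5$. By scaling and the Sobolev inequality,
$$\|\nabla U_k^\pm\|_{L^2(\mathbb R^3)}+\|U_k^\pm\|_{L^6(\mathbb R^3)}\le C .$$
Along a subsequence, $U_k^\pm\rightharpoonup U^\pm$ in $W^{1,2}_{\rm loc}(\mathbb R^3)$, and the traces on $\{X_3=0\}$ converge in $L^2_{\rm loc}$.

**Step 2: energy.** We argue as in [4, 5]. Let $S\Subset\mathbb H^-$ be open. For large $k$, (3.1) gives $a_kS\subset B_k^-\cap D_{r_0}(0)$.

Let $\chi_k$ be the indicator of $\{|\nabla U_k^-|\le a_k^{-1/2}\}$. Then $\chi_k\to1$ boundedly in measure, so $\chi_k\nabla U_k^-\rightharpoonup\nabla U^-$ in $L^2(S)$. Write $R_k$ for the rotation of the $i$-th grain. Using $W_i\geq0$ and a Taylor expansion where $\chi_k=1$, we find
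$$a_k^{-5}\int_{a_kS}W_i(\mathrm{Id}+R_k^T\nabla u_k^-R_k)\,dx\ \ge\ \frac12\int_SQ_i(\chi_kR_k^T\nabla U_k^-R_k)\,dX-o(1).$$
We use weak lower semicontinuity, let $S$ exhaust $\mathbb H^-$, and do the same on $\mathbb H^+$. This proves the bound on $E_c^k$. The bound on $e_c^k$ follows in the same way.

**Step 3: the constraint.** We blow up a second time, at the scale $a_k^2$ of the overlap. For $X'\in\mathbb R^2$ define
$$v_{k,X'}^\pm(\xi)=\xi+U_k^\pm(X'+a_k\xi).$$
At the point $x=a_kX'+a_k^2\xi$ we have $x+u_k^\pm(x)=a_kX'+a_k^2v^\pm_{k,X'}(\xi)$. So $v^\pm_{k,X'}$ are the two deformations, written in one common system of coordinates.

For every $L>0$, Fubini's theorem gives
$$\int_{\mathbb R^2}\int_{D_L(0)}|\nabla v^\pm_{k,X'}-\mathrm{Id}|^2\,d\xi\,dX'\le CL^2a_k\|\nabla U_k^\pm\|_{L^2}^2\to0 .$$
Moreover,
$$\|U_k^\pm(\cdot,s)-U_k^\pm(\cdot,0)\|_{L^2(\mathbb R^2)}\le|s|^{1/2}\|\partial_3U_k^\pm\|_{L^2}.$$
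Together with the convergence of the traces and the continuity of translations in $L^2$, this yields
$$\int_{|X'|<L}\int_{D_L(0)}|U_k^\pm(X'+a_k\xi)-U^\pm(X')|^2\,d\xi\,dX'\to0 .$$
Hence, along a further subsequence and for a.e. $X'$,
$$v_{k,X'}^\pm\to\mathrm{id}+U^\pm(X')\qquad\text{in }W^{1,2}_{\rm loc}(\mathbb R^3). \tag{3.4}$$

Fix such an $X'$. By (3.1)–(3.2), in the variable $\xi$ the two bodies eventually contain every compact subset of, respectively,
$$\Sigma^-=\{\xi_3<-\tfrac12A_c^-X'\cdot X'\},\qquad \Sigma^+=\{\xi_3>-d+\tfrac12A_c^+X'\cdot X'\}.$$
Suppose that (2.1) fails at $X'$. Then the half-spaces $\Sigma^\pm+U^\pm(X')$ both contain some closed ball $\overline D$. By (3.4), the maps $\xi\mapsto v_{k,X'}^\pm(\xi-U^\pm(X'))$ converge to the identity in $W^{1,2}(D)$. On $D$ they only involve points of the respective bodies. Lemma 3.1 then contradicts non-interpenetration. Therefore $U\in\mathcal K_c(d)$. ∎

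*Proof of Lemma 3.3.* It is enough to show that any sequence in normal position with $\delta^k=a_k^2\to0$ has a subsequence along which the corrections exist. Pass to a subsequence satisfying (3.1)–(3.2). By Proposition A.1 there are $U^\pm\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ and $\gamma>0$ such that $\mathcal E_c(U)\le(1+\frac\sigma2)\frac25\kappa_c$ and
$$U_3^+(X')-U_3^-(X')\ge1-\tfrac12A_cX'\cdot X'+\gamma\qquad\forall X'\in\mathbb R^2. \tag{3.5}$$

Put $u_k^\pm(x)=a_k^2U^\pm(x/a_k)$. The conditions on support and size hold for large $k$. By (W2) and dominated convergence, the energy is $a_k^5(\mathcal E_c(U)+o(1))$. Similarly,
$$e_c^k=a_k^5\big(\|\nabla U^-\|^2_{L^2(\mathbb H^-)}+\|\nabla U^+\|^2_{L^2(\mathbb H^+)}+o(1)\big),$$
which is at most $Ca_k^5$ by Korn's inequality (A.1).

Suppose that for infinitely many $k$ there are $x_k^\pm\in B_k^\pm$ with $x_k^-+u_k^-(x_k^-)=x_k^++u_k^+(x_k^+)$. Then $|x_k^+-x_k^-|=O(a_k^2)$. Since $x^+_{k,3}\ge-a_k^2$, Lemma B.1(ii) gives
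$$c_0|x_k^-|^2\le-x^-_{k,3}=O(a_k^2).$$
Along a subsequence, $x_k^\pm/a_k$ therefore converge to the same point $(X',0)$. Taking third components and using (3.1)–(3.2), we obtain
$$0=\frac{x^+_{k,3}-x^-_{k,3}}{a_k^2}+U_3^+\Big(\frac{x_k^+}{a_k}\Big)-U_3^-\Big(\frac{x_k^-}{a_k}\Big)\ge-1+\tfrac12A_cX'\cdot X'+U_3^+(X')-U_3^-(X')+o(1).$$
This contradicts (3.5). ∎

## 4 Stability alternative

We now add the loads. Since $K$ is bounded, $F$ is bounded on $\mathcal A$. Moreover, $|F(y)-F(q)|\le C\|y-q\|_{L^2}$.

*Proof of Corollary 2.2.* Let $J_\varepsilon(y)\le\inf J_\varepsilon+\varepsilon^2$. Comparison with an optimal placement gives $E(y)\le C\varepsilon$. Apply Theorem 2.1(i) with $\eta/2$. By Young's inequality,
$$J_\varepsilon(y)\ge E(y)-C\varepsilon\sqrt{E(y)}-\varepsilon F(q)\ge(1-\eta)E^{\mathrm H}(q)-\varepsilon F(q)-C_\eta\varepsilon^2 .$$
Conversely, a minimizer $q$ of $(1+\eta)E^{\mathrm H}-\varepsilon F$ has $E^{\mathrm H}(q)\le C\varepsilon$. So Theorem 2.1(ii) applies with $\eta/2$, and Young's inequality gives the upper bound. ∎

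Our main tool is comparison with test placements. By Theorem 2.1(ii),
$$E^{\mathrm H}(\hat q^\varepsilon)=O(\varepsilon^{5/3})\quad\Longrightarrow\quad\inf J_\varepsilon\le J^{\mathrm H}_\varepsilon(\hat q^\varepsilon)+o(\varepsilon^{5/3}), \tag{4.1}$$
because the error in the work of the loads is $O(\varepsilon^{11/6})$. Since $F$ and the overlaps are $C^1$ near $\mathcal P$, whenever $q^k\to q\in\mathcal P$ and $t_k\to0$ we have
$$\begin{aligned}\delta_c(e^{t_kV}q^k)&=\delta_c(q^k)+t_kD\delta_c(q)V+o(t_k),\\ F(e^{t_kV}q^k)&=F(q^k)+t_kDF(q)V+o(t_k),\end{aligned} \tag{4.2}$$
uniformly for bounded $V$.

**Lemma 4.1.** *We always have $\liminf_{\varepsilon\to0}\varepsilon^{-5/3}\Delta_\varepsilon\ge\Phi_*$.*

*Proof.* Let $q\in\mathcal O$ and use $\hat q^\varepsilon=e^{\varepsilon^{2/3}V}q$ in (4.1). By (4.2),
$$\liminf\varepsilon^{-5/3}\Delta_\varepsilon\ge DF(q)V-\frac25\sum_{c:\,\delta_c(q)=0}\kappa_c(q)\big(D\delta_c(q)V\big)_+^{5/2}.$$
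The convex conjugate of $s\mapsto\frac25\kappa s_+^{5/2}$ is $\frac35\kappa^{-2/3}p^{5/3}$ for $p\ge0$, and $+\infty$ for $p<0$. We use the duality formula
$$(g\circ T)^*(\ell)=\inf\{g^*(p):T^*p=\ell\},$$
valid for a finite convex function $g$ and a linear map $T$ [15, Theorem 16.3]. It shows that the supremum over $V$ equals $\inf_{\Lambda(q)}\Phi(q,\cdot)$. ∎

*Proof of Theorem 2.3.* If (C) fails, then $\Phi_*=+\infty$ and Lemma 4.1 applies. By Lemma B.2, (S) implies (C), so (S) fails. ∎

*Proof of Theorem 2.4.* **Step 1: the limit is optimal.** Write $E_\varepsilon=E(y^\varepsilon)$. Comparison with an optimal placement gives
$$E_\varepsilon\le\varepsilon\big(F(y^\varepsilon)-F_*\big)+o(\varepsilon^{5/3}). \tag{4.3}$$
In particular $E_\varepsilon\le C\varepsilon$. By Theorem 2.1(i),
$$\|y^\varepsilon-q^\varepsilon\|^2_{W^{1,2}}\le CE_\varepsilon,\qquad E^{\mathrm H}(q^\varepsilon)\le(1+o(1))E_\varepsilon .$$
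Thus every limit point $\bar q$ of $(q^\varepsilon)$ lies in $\mathcal P$. Dividing (4.3) by $\varepsilon$ gives $F(\bar q)\ge F_*$. This proves (a).

**Step 2: exclusion of larger energies.** Suppose that $E_\varepsilon/\varepsilon^{5/3}\to+\infty$ along a subsequence, with $q^\varepsilon\to\bar q$. Following [9, 17], we rescale by the energy of the sequence itself.

Put $t=E_\varepsilon^{2/5}$. All overlaps of $q^\varepsilon$ are at most $Ct$, so Lemma B.2 gives $F(q^\varepsilon)-F_*\le Ct$. By (4.3),
$$E_\varepsilon\le C\varepsilon E_\varepsilon^{2/5}+C\varepsilon E_\varepsilon^{1/2}+o(\varepsilon^{5/3}).$$
Dividing by $E_\varepsilon$ gives $1\le o(1)$, a contradiction. Hence $E_\varepsilon\le C\varepsilon^{5/3}$.

The same two steps, with $E^{\mathrm H}$ in place of $E$, show that minimizers of $J_\varepsilon^{\mathrm H}$ have Hertz energy $O(\varepsilon^{5/3})$.

**Step 3: reduction to the Hertz energy.** By Step 2, Theorem 2.1(i) and (4.1),
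$$J^{\mathrm H}_\varepsilon(q^\varepsilon)\le J_\varepsilon(y^\varepsilon)+o(\varepsilon^{5/3})\le\min J_\varepsilon^{\mathrm H}+o(\varepsilon^{5/3}).$$
Therefore $\inf J_\varepsilon$, $J_\varepsilon(y^\varepsilon)$, $J^{\mathrm H}_\varepsilon(q^\varepsilon)$ and $\min J_\varepsilon^{\mathrm H}$ all agree up to $o(\varepsilon^{5/3})$. In particular,
$$E_\varepsilon=E^{\mathrm H}(q^\varepsilon)+o(\varepsilon^{5/3}). \tag{4.4}$$

**Step 4: balance of forces.** Let $t=\varepsilon^{2/3}$. Along a subsequence, $\delta_c(q^\varepsilon)/t\to\tilde d_c\in[-\infty,+\infty)$. Set $d_c=(\tilde d_c)_+$.

Compare $q^\varepsilon$ with $e^{tV}q^\varepsilon$. By Step 3 and (4.2), $V=0$ minimizes the $C^1$ function
$$V\mapsto\frac25\sum_c\kappa_c(\bar q)\big(\tilde d_c+D\delta_c(\bar q)V\big)_+^{5/2}-DF(\bar q)V .$$
Differentiating, we get $\sum_c\bar p_cD\delta_c(\bar q)=DF(\bar q)$. If $\bar p_c>0$, then $\delta_c(\bar q)=0$. This proves (b), and (c) follows from (4.4).

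**Step 5: the local fields.** Apply Lemma 3.2 with $a=\varepsilon^{1/3}$ to each pair with $d_c>0$. The rigid motions leading to normal position converge along a subsequence, so we obtain limits $U^c\in\mathcal K_c(d_c)$ in the original coordinates. The regions defining the energies $E_c$ are disjoint. Hence, by (c),
$$\sum_{d_c>0}\mathcal E_c(U^c)\le\lim\varepsilon^{-5/3}E_\varepsilon=\sum_{d_c>0}\ \min_{\mathcal K_c(d_c)}\mathcal E_c .$$
So each $U^c$ is the unique minimizer, which proves (d). ∎

*Proof of Theorem 2.5.* It suffices to argue along a subsequence as in Theorem 2.4. With $t=\varepsilon^{2/3}$, Step 3 above gives
$$\varepsilon^{-5/3}\Delta_\varepsilon=\frac{F(q^\varepsilon)-F_*}{t}-\frac25\sum_c\kappa_c(\bar q)d_c^{5/2}+o(1). \tag{4.5}$$
We claim that, along a further subsequence, there is $p\in\Lambda(\bar q)$ such that
$$\limsup\frac{F(q^\varepsilon)-F_*}{t}\le\sum_cp_cd_c,\qquad\Phi(\bar q,p)\le\Phi_*. \tag{4.6}$$
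Under (D), this follows from Lemma B.2 and the definition of $\Phi_*$.

Assume (L). Since $\Delta_\varepsilon\ge0$, (4.5) gives $F(q^\varepsilon)\ge F_*-o(t)$. By Lemma B.2 there are placements in $\mathcal P$ at distance $O(t)$ from $q^\varepsilon$. Applying (L) to them shows that $\operatorname{dist}(q^\varepsilon,\mathcal O)=O(t)$. So we can write $q^\varepsilon=e^{tV^\varepsilon}\hat q^\varepsilon$, with $\hat q^\varepsilon\in\mathcal O$ and $V^\varepsilon$ bounded.

Let $p^\varepsilon$ minimize $\Phi(\hat q^\varepsilon,\cdot)$ on $\Lambda(\hat q^\varepsilon)$. By Lemma B.2 these forces are bounded. Along a subsequence $p^\varepsilon\to p\in\Lambda(\bar q)$, and $\Phi(\bar q,p)\le\Phi_*$. Since $\delta_c(\hat q^\varepsilon)=0$ whenever $p_c^\varepsilon>0$, (4.2) yields
$$F(q^\varepsilon)-F_*=t\sum_cp_c^\varepsilon D\delta_c(\hat q^\varepsilon)V^\varepsilon+o(t)=\sum_cp_c^\varepsilon\delta_c(q^\varepsilon)+o(t).$$
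This proves (4.6).

Combining Lemma 4.1, (4.5), (4.6) and Young's inequality, we find
$$\Phi_*\le\liminf\frac{\Delta_\varepsilon}{\varepsilon^{5/3}}\le\limsup\frac{\Delta_\varepsilon}{\varepsilon^{5/3}}\le\sum_c\Big(p_cd_c-\frac25\kappa_c(\bar q)d_c^{5/2}\Big)\le\Phi(\bar q,p)\le\Phi_* .$$
All these inequalities are equalities. Equality in Young's inequality gives $p=\bar p$. ∎

We end the section with three examples, each involving a single grain.

**Example 4.2.** Let $\Omega$ be a ball with $f=-e_3$, inside a larger cube with a horizontal floor. Every placement resting on the floor is optimal. The only equilibrium has force $|\Omega|$ at the floor and no other force, so (S) and (D) hold. By Theorem 2.5, an anisotropic ball turns so as to minimize the stiffness $\kappa$ of its contact with the floor. Its indentation is $(\varepsilon|\Omega|/\kappa)^{2/3}(1+o(1))$.

**Example 4.3.** Let an isotropic ball with $f=-e_3$ rest in a pyramidal funnel. Suppose that in its unique lowest position it touches four or more faces, and not the lid. Rigid statics does not in general determine the forces. Condition (S) holds by Remark B.3. Condition (L) holds because $F$ is linear in the centre, which ranges over a polytope. All stiffnesses are equal, so $\bar p$ is the unique equilibrium minimizing $\sum_cp_c^{5/3}$.

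**Example 4.4.** Let
$$\Omega=\{x_1^2+x_2^2+4x_3^2<4\},\qquad K=[-3,3]^2\times[-1,1],\qquad f=-(1+x_1/2)e_3 .$$
In every placement of $\mathcal P$ the spheroid is horizontal, and $F_*=0$. All contact forces pass through its centre, while the weight has a nonzero moment about the centre. Thus (C) fails.

If the axis is tilted by an angle $\vartheta\in[0,\pi/2]$, the larger of the overlaps with floor and lid is
$$\delta=|b_3|+\sqrt{1+3\sin^2\vartheta}-1 .$$
Hence $F(q)\le C\sqrt\delta$, and tilting in the right direction with $b=0$ attains this order. By Corollary 2.2, $\Delta_\varepsilon$ is comparable to $\max_\delta(\varepsilon\sqrt\delta-\delta^{5/2})$, that is, to $\varepsilon^{5/4}$.

## A The half-space problem

We first recall Korn's inequality in the form
$$\|\nabla U\|_{L^2(\mathbb H^\pm)}\le C\|\operatorname{sym}\nabla U\|_{L^2(\mathbb H^\pm)}\qquad\forall U\in\mathcal D^\pm. \tag{A.1}$$
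It follows from the scale-invariant inequality on half-balls. The skew matrix subtracted there tends to zero as the radius grows, because $\nabla U\in L^2$.

**Proposition A.1.** *The functional $\mathcal E_c$ has a unique minimizer on $\mathcal K_c(d)$. The minimum is $\frac25\kappa_cd^{5/2}$, where $\kappa_c$ is continuous in $q$ and lies between two positive constants. For $d=1$, the minimum is the infimum of $\mathcal E_c$ over smooth compactly supported pairs that satisfy (2.1) everywhere with a uniform positive margin, with $U^+=0$ for a wall.*

*Proof.* The set $\mathcal K_c(d)$ is nonempty, closed and convex, and does not contain $0$. By (A.1) and the Sobolev inequality, $\mathcal E_c$ is the square of an equivalent Hilbert norm. So the minimizer exists and is unique, and the minimum is positive. The scaling $U\mapsto d\,U(\cdot/\sqrt d)$ gives the power $5/2$.

Rotate so that $\nu_c=e_3$. The minimum increases with the two quadratic forms and is homogeneous of degree $1$ in them. It decreases with $A_c$ and, by scaling, is homogeneous of degree $-\frac12$ in it. It is therefore continuous in these data, which range over a compact set.

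For the last statement, let $g(X')=1-\frac12A_cX'\cdot X'$, and extend the minimizers evenly to $\mathbb R^3$. We modify them in three stages.

1. Multiply both by a cut-off $0\le\chi\le1$ equal to one on a large ball containing $\{g\ge-1\}$. The constraint is preserved, since $\chi g\ge g$. The change in the $L^2$ norm of the gradients is small if $\chi$ is a large dilation of a fixed cut-off.
2. Mollify in $X'$. This gives continuous, compactly supported maps that satisfy the constraint up to a uniformly small error. A further mollification in $X_3$ converges uniformly and makes them smooth.
3. Fix a smooth compactly supported $\zeta\ge0$ equal to one on a neighbourhood of $\operatorname{supp}\chi$, and subtract $2\gamma\zeta e_3$ from $U^-$, with $\gamma\in(0,1)$ small.

If the mollifications are fine enough, the resulting pair satisfies the constraint with margin $\gamma$, and its energy is close to the minimum. ∎

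**Remark A.2.** Let $Q_i(M)=2\mu_i|\operatorname{sym}M|^2+\lambda_i(\operatorname{tr}M)^2$, and similarly for $j$. Suppose that $A_c=r^{-1}\mathrm{Id}$, and put
$$\frac1Y=\frac{\lambda_i+2\mu_i}{4\mu_i(\lambda_i+\mu_i)}+\frac{\lambda_j+2\mu_j}{4\mu_j(\lambda_j+\mu_j)} .$$
The classical solution [7], [8, Chapter 4] consists of the decaying equilibria of the two half-spaces under the normal pressure
$$P(X')=\frac{2Y}{\pi r}\big(rd-|X'|^2\big)_+^{1/2}.$$
It satisfies (2.1), with equality where $P>0$. By convexity it is the minimizer. Its energy is $\frac12\int P\,\big(d-\frac{|X'|^2}{2r}\big)\,dX'=\frac8{15}Y\sqrt r\,d^{5/2}$. Hence $\kappa_c=\frac43Y\sqrt r$, which is Hertz's constant.

## B Fine properties of placements

**Lemma B.1.** *There are $\delta_0,r_0,c_0>0$, depending only on the grain types and the wall normals, such that the following hold.*

*(i) On a neighbourhood of $\{\delta_c\le\delta_0\}$, the objects $\nu_c$, $z_c^\pm$, $A_c^\pm$ are well defined and continuous. There $\delta_c$ is $C^1$, with the derivative given in Section 2.1.*

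*(ii) If $z$ is a boundary point of a placed grain $B$, with outer normal $\nu$, then $\nu\cdot(z-x)\ge c_0|x-z|^2$ for all $x\in\overline B$.*

*(iii) Let $q\in\mathcal P_0$. If two distinct pairs share a grain and both have overlap at least $-\delta_0$, then their contact points on that grain are at distance at least $2r_0$. In particular, each grain belongs to a bounded number of such pairs.*

*Proof.* By Blaschke's rolling theorem [16, Section 3.2], each closed grain is the Minkowski sum of a convex body and a ball of some radius $r_1>0$. It is also contained in a ball of fixed radius tangent at any given boundary point. The second fact gives (ii).

For (i), the case of a wall is immediate, with $\nu_c=m_j$. For two grains, $\delta_c$ is the minimum over the unit sphere of the support function $h$ of
$$\overline{B_i}-\overline{B_j}=S+\overline{D_{r_1}(0)},$$
where $S$ is compact and convex. If $\delta_c<r_1$, then $0\notin S$. The minimizing direction is then unique, being determined by the point of $S$ nearest to $0$, and so it is continuous in $q$.

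The grains are strictly convex, so $h$ is $C^1$ in $(q,\nu)$. Its gradient in $\nu$ is the difference of the two supporting points, and at the minimum this gradient equals $\delta_c\nu_c$. Finally, the minimum of a $C^1$ family with a unique minimizer is $C^1$, and is differentiated at fixed $\nu_c$. This proves (i) for any $\delta_0<r_1$.

If (iii) failed for arbitrarily small $\delta_0$ and $r_0$, in the limit two bodies would touch a grain at the same point $z$. Both would contain $z+s\nu$ for small $s>0$, where $\nu$ is the outer normal of the grain. If one of them is a grain, this contradicts the fact that their limiting overlap is nonpositive. If both are walls, they have the same normal, which is excluded. ∎

The next lemma is a form of a standard sensitivity estimate in nonlinear programming [6]. Condition (S) is the Mangasarian–Fromovitz condition at the optimal placements.

**Lemma B.2.** *Assume (S). Then the sets $\Lambda(q)$, $q\in\mathcal O$, are nonempty and uniformly bounded. Moreover, let $q^k\to\bar q\in\mathcal O$ and $t_k\to0^+$, and suppose that $\limsup\delta_c(q^k)/t_k\le d_c$ with $d_c\in[0,+\infty)$. Then $\operatorname{dist}(q^k,\mathcal P)=O(t_k)$ and*
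$$\limsup_k\frac{F(q^k)-F_*}{t_k}\le\max_{p\in\Lambda(\bar q)}\sum_cp_cd_c .$$

*Proof.* Call a pair active if $\delta_c(\bar q)=0$. There is no self-stress at $\bar q$, so by separation there is $V_0$ with $D\delta_c(\bar q)V_0<0$ for all active pairs. Consider the linear program
$$\inf\{-DF(\bar q)V:\ D\delta_c(\bar q)V\le-d_c\ \text{ for all active }c\}. \tag{B.1}$$
Large multiples of $V_0$ are feasible. Adding a small multiple of $V_0$ makes any feasible $V$ strictly feasible.

If $V$ is strictly feasible, (4.2) shows that $e^{t_kV}q^k\in\mathcal P$ for large $k$. This gives the bound on the distance. It also gives $F(e^{t_kV}q^k)\le F_*$, that is,
$$\limsup_k\frac{F(q^k)-F_*}{t_k}\le-DF(\bar q)V .$$
Applying this to the constant sequence $\bar q$ shows that the value of (B.1) is nonnegative. By linear programming duality, $\Lambda(\bar q)\neq\emptyset$ and the value is $\max_{\Lambda(\bar q)}\sum_cp_cd_c$.

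Finally, if $p^k\in\Lambda(\hat q^k)$ with $\hat q^k\in\mathcal O$ and $|p^k|\to\infty$, a limit of $p^k/|p^k|$ is a self-stress at an optimal placement. This contradicts (S). ∎

**Remark B.3.** Suppose that the planes of all the walls touched in a placement $q\in\mathcal P$ pass through a common point $z_0$. Choose $\zeta_i\in B_i$ and take the translations $V_i=\zeta_i-z_0$. For two touching grains, $D\delta_cV=\nu_c\cdot(\zeta_i-\zeta_j)<0$. For a touched wall, $D\delta_cV=m_j\cdot(\zeta_i-z_0)<0$. Hence $q$ carries no self-stress, whatever the number of grains.
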